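\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint,enumitem,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Hb}{\mathbf H}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tW}{\widetilde W}
\newcommand{\tE}{\widetilde{\mathbf E}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
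\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Intermittency and the scaling limit of passive scalar turbulence\\
in stochastic fluid mechanics at fixed Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A passive scalar stirred by a smooth chaotic flow is expected to follow Batchelor's $|k|^{-1}$ law and to be intermittent. Bedrossian, Blumenthal and Punshon-Smith proved a cumulative form of the law for the stochastic Navier--Stokes equations, and asked for the exponents that describe the intermittency.

We answer this question for the 2D Navier--Stokes equations at any fixed Reynolds number, and identify the full small-scale law of the scalar. All the exponents vanish: the flatness of every order is bounded uniformly in the scale and in the diffusivity, the structure functions scale normally, and the dissipation field has bounded moments. Throughout the inertial range the magnified scalar converges to a scale-invariant random distribution which varies in a single random direction. This limit is far from Gaussian. The $L^p$ norms of its Littlewood--Paley coefficients lie between $cp/\log p$ and $Cp$, so their tails are essentially exponential. We also show that the one-point distribution of the scalar has a Gaussian core and exponential tails, as predicted by Shraiman and Siggia and by Chertkov, Falkovich, Kolokolov and Lebedev.
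\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

The power spectrum of a turbulent field records how much of the field lives at each scale. It does not say whether that amount is spread evenly or is carried by rare, intense structures. The second possibility is called \emph{intermittency}. We study it for a passive scalar on $\T^2=(\R/2\pi\mathbb Z)^2$,
\begin{equation}\label{eq:AD}
\partial_t g^\kappa_t+u_t\cdot\nabla g^\kappa_t-\kappa\Delta g^\kappa_t=b\,\dot\beta_t ,
\end{equation}
where $b\neq0$ is smooth with mean zero and $\beta$ is a Brownian motion. The velocity is independent of $\beta$ and solves the stochastic Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_tu_t+u_t\cdot\nabla u_t+\nabla p_t-\nu\Delta u_t=Q\dot W_t,\qquad \operatorname{div}u_t=0 .
\end{equation}
The viscosity $\nu>0$ is arbitrary but fixed, while $\kappa\to0$. This is the Batchelor regime \cite{Bat}.

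Let $g^\kappa$ be the statistically stationary scalar. Building on their work on Lagrangian chaos and mixing \cite{BBPS1,BBPS2,BBPS3}, Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS4} proved that its mean $L^2$ mass below frequency $N$ is comparable to $\log N$ for $1\ll N\le\kappa^{-1/2}$. They ranked intermittency as the most important of the remaining problems \cite[Section 1.4]{BBPS4}. With $\pi_N$ a projection to frequencies $|k|\approx N$, they asked for exponents $\zeta(p)$, should they exist, such that the \emph{flatness} satisfies
\begin{equation}\label{eq:flat}
F_p(N):=\frac{\E\|\pi_Ng^\kappa\|_{L^{2p}}^{2p}}{\big(\E\|\pi_Ng^\kappa\|_{L^2}^2\big)^p}\approx N^{\zeta(p)} .
\end{equation}

Later work on this regime has concerned the $L^2$ mass. Cooperman and Rowan treated degenerate forcing \cite{CR1} and proved Batchelor's law on most annuli of constant width \cite{CR2}. Deterministic sources were treated for certain model flows in \cite{LM,BC}, and uneven angular distribution of the mass was found in \cite{BH,BC}. Rigorous results on scalar intermittency exist in other settings, such as random linear shears \cite{BM} and specially constructed rough flows \cite{HCR}.

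We prove that $\zeta(p)=0$ for every $p$, with no logarithmic correction, and that $F_p(N)$ converges. The limit grows in $p$ roughly as $p^{2p}$, against $p^p$ for a Gaussian field. Both facts are part of a description of the whole small-scale law of $g^\kappa$.

\subsection{Review of the linear flow argument}

Let $\phi_{0,-s}$ be the map taking a fluid particle at time $0$ to its position at time $-s$, and ignore diffusion. Test the scalar against a mean-zero bump $K$ at position $x$ and scale $\ell$. Given the velocity, the result is Gaussian with variance $\int_0^\infty a(s)^2\dd s$, where
\begin{equation}\label{eq:a}
a(s)=\int_{\R^2}K(y)\,b\big(\phi_{0,-s}(x+\ell y)\big)\dd y .
\end{equation}
As $s$ increases, the disc of radius $\ell$ is drawn out into a filament. While the filament is short, $b$ is almost constant on it and $a(s)$ is small because $\int K=0$. Once it is long, $b$ should average out along it. The variance is therefore roughly the time that the filament spends at length of order one. The law of this time should not depend on $\ell$, and it should have an exponential tail, produced by long pauses in the stretching.

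Physicists have developed this picture in detail for velocities that are linear in space. It predicts logarithmic structure functions and a distribution with a Gaussian core and exponential tails \cite{SS,CFKL,BF}. Non-Gaussian fourth-order correlations and the statistics of the dissipation were computed in \cite{BCKL} and \cite{CFK}.

\subsection{Going beyond linear flows}

The filament matters exactly when its length is of order one, and at that scale a solution of \eqref{eq:NS} is not linear. Exponential mixing in $H^{-1}$ shows only that $a(s)$ is small for $s\ge C\log(1/\ell)$. This bounds the variance by $C\log(1/\ell)$ and loses a factor $(\log N)^p$ in the numerator of \eqref{eq:flat}. Two ideas remove the loss.

\subsubsection{Mixing of filaments}
The filament has width about $\ell^2$, far too thin for an $H^{-1}$ estimate to see. However, its direction at a given time is determined by the \emph{future} of the velocity, and the scalar on it by the \emph{past}. Given the past, the direction cannot concentrate on short arcs. Averaging over directions, in the spirit of Marstrand's projection theorem, we show that any bounded function of the past which is small in $H^{-1}$ has small averages along the filament (Lemma \ref{lem:filament}). Non-concentration of this kind goes back to Guivarc'h \cite{Gui}. The equidistribution of curves pushed forward by random flows with independent increments is studied in \cite{DKK,DD}.

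\subsubsection{Moving the origin of time}
The filament evolves backward in time and reaches unit length at a random moment. The known estimates for \eqref{eq:NS} all run forward. We use stationarity to move the origin of time to that moment. The cost is the time which the logarithm of the stretching spends in a unit interval, and this has bounded moments (Lemma \ref{lem:occ}). The same change of origin reduces the limit $\ell\to0$ to a renewal theorem.

\subsection{Main results}

We keep the hypothesis of \cite{BBPS4} on the forcing.

\begin{assumption}\label{ass}
$W$ is a cylindrical Wiener process on mean-zero, divergence-free $L^2$ fields. The operator $Q$ is diagonal in the real Fourier basis, with eigenvalues $q_k\approx|k|^{-\alpha}$ for some $\alpha>5$.
\end{assumption}

Let $\Hb\subset C^3$ be the space of mean-zero, divergence-free fields in $H^\sigma$, where $\sigma\in(\alpha-2,\alpha-1)$ and $\sigma>4$. Let $\mu$ be the stationary measure of \eqref{eq:NS}. For $\kappa>0$ the pair $(u,g^\kappa)$ has the unique stationary law $\mu^\kappa$ of \eqref{eq:AD}--\eqref{eq:NS}, and $(u,g^0)$ has the limiting law $\mu^0$ (see Section \ref{sec:scalar}).

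Lebesgue measure on $\T^2$ is normalized, and $x$ always denotes a uniformly distributed point independent of $(u,\beta)$. Thus $\E$ includes an average in space. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Fix a smooth radial $\varphi:\R^2\to[0,1]$ equal to $1$ on the unit disc $B_1$ and to $0$ outside $B_2$. For dyadic $N$, let $\pi_{\le N}$ be the Fourier multiplier $\varphi(k/N)$, and let $\pi_N=\pi_{\le N}-\pi_{\le N/2}$.

Throughout, $0\le\kappa\le\kappa_0$ with $\kappa_0>0$ small. Constants $c,C>0$, and those implicit in $\lesssim$ and $\approx$, may depend on $\nu,Q,b,\varphi$. They never depend on $\kappa$, the scale, or time.

\subsubsection{Absence of anomalous scaling}

\begin{theorem}[The exponents vanish]\label{thm:A}
The following hold for all $p\ge1$.
\begin{enumerate}[label=(\alph*)]
\item For every dyadic $N\ge1$,
\[
\E\exp\big(c|\pi_Ng^\kappa(x)|\big)\le C .
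\]
If $C\le N\le c\kappa^{-1/2}$, then also $\E|\pi_Ng^\kappa(x)|^2\ge c$, and hence $1\le F_p(N)\le(Cp)^{2p}$.
\item For $\kappa>0$ and $C\sqrt\kappa\le\ell\le1$,
\[
\E\fint_{\Sph^1}|g^\kappa(x+\ell\xi)-g^\kappa(x)|^{2p}\dd\xi\approx_p\big(\log(\ell/\sqrt\kappa)\big)^p .
\]
\item For $\kappa>0$, we have $\E\big(\kappa|\nabla g^\kappa(x)|^2\big)^p\approx_p1$.
\end{enumerate}
\end{theorem}

\begin{remark}
In \cite{BBPS4} the flatness is written with sharp projections. For the square shells $N/2<|k|_\infty\le N$ we again get $F_p(N)\approx_p1$, by (a), M.~Riesz's theorem and Lemma \ref{lem:lower}. We do not treat sharp circular shells, whose projections are not uniformly bounded on $L^{2p}$ for $p>1$.
\end{remark}

The next result answers a further question of \cite{BBPS4}, on the Onsager-type critical regularity at $\kappa=0$. Here $B^0_{2,c}$ is the space of distributions with $\|\pi_Nf\|_{L^2}\to0$.

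\begin{corollary}\label{cor:Ons}
$\mu^0(\Hb\times B^0_{2,c})=0$.
\end{corollary}

\subsubsection{The scaling limit}

Let $\mathcal S_0$ be the space of real Schwartz functions on $\R^2$ with integral zero. The scalar magnified around $x$, modulo constants, is described by
\[
g^\kappa_\ell(K)=\int_{\R^2}K(y)\,g^\kappa(x+\ell y)\dd y,\qquad K\in\mathcal S_0 .
\]
In particular $\pi_Ng^\kappa(x)=g^\kappa_{1/N}(K_\pi)$ for a fixed $K_\pi\in\mathcal S_0$.

\begin{theorem}[Scaling limit]\label{thm:B}
There is a nonzero random distribution $G$ on $\R^2$, defined modulo constants, such that for every $K\in\mathcal S_0$,
\[
g^\kappa_\ell(K)\to G(K)\quad\text{in law and with all moments, as }\ell\to0\text{ and }\kappa/\ell^2\to0 .
\]
The law of $G$ is invariant under translations and dilations. Moreover
\[
G(y)=\Gamma(n\cdot y),
\]
where $\Gamma$ is a random distribution on $\R$ modulo constants and $n$ is an independent unit vector, distributed as a normal to the unstable direction of the Lagrangian flow.
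\end{theorem}

By linearity the convergence holds jointly for finitely many test functions. The profile $\Gamma$ is given explicitly in \eqref{eq:Gamma}. It is the source accumulated over all times along a stable manifold of the Lagrangian flow.

\subsubsection{Exponential tails}

By Theorem \ref{thm:B}, $F_p(N)$ tends to a limit $F^*_p$ as $N\to\infty$ and $\kappa N^2\to0$.

\begin{theorem}[Exponential tails]\label{thm:C}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For $p\ge2$,
\[
\Big(\frac{cp}{\log p}\Big)^{2p}\le F^*_p\le(Cp)^{2p} .
\]
Moreover $\Pb(|G(K_\pi)|>s)=\exp(-s^{1+o(1)})$ as $s\to\infty$, and $F_p^*$ exceeds its Gaussian value for every $p>1$.
\item For $\kappa>0$ and $0\le s\le\kappa^{-1/4}$,
\[
c\exp\Big(-\frac{Cs^2}{s+|\log\kappa|}\Big)\le\Pb\big(|g^\kappa(x)|>s\big)\le C\exp\Big(-\frac{cs^2}{s+|\log\kappa|}\Big).
\]
\end{enumerate}
\end{theorem}

So the scalar is intermittent in the sense that large values are much more frequent than in a Gaussian field. This effect persists at arbitrarily small scales, but it does not grow along the cascade.

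\subsection{Open problems}
\begin{itemize}[leftmargin=*]
\item \textbf{Three dimensions.} The proofs use the structure of $SL_2(\R)$, so they do not cover the 3D hyperviscous system of \cite{BBPS4}. An extension seems to require a quantitative gap between Lyapunov exponents.
\item \textbf{The exact tail.} We do not know whether the factor $\log p$ in Theorem \ref{thm:C}(a) can be removed.
\item \textbf{Critical regularity.} It remains open whether $\E\sup_N\|\pi_Ng^0\|^2_{L^2}$ is finite.
\end{itemize}

\section{Preliminaries}

\subsection{Lagrangian chaos and uniform mixing}

Let $(u_t)_{t\in\R}$ be the stationary solution of \eqref{eq:NS}. Let $\tW$ be an independent two-sided planar Brownian motion, and write $\tE$ for the expectation over it. Let $\phi_{s,t}=\phi^\kappa_{s,t}$ take positions at time $s$ to positions at time $t$ along
\[
\mathrm dx_t=u_t(x_t)\dd t+\sqrt{2\kappa}\dd\tW_t .
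\]
The noise is additive, so $\phi_{s,t}$ is defined pathwise for both orders of $s$ and $t$. It is an area-preserving $C^3$ diffeomorphism. Put $A_t(z)=D\phi_{0,t}(z)\in SL_2(\R)$, and recall that $\|A^{-1}\|=\|A\|$ in this group. Let $\mathscr G_t$ be the $\sigma$-algebra generated by $u$ and the increments of $\tW$ up to time $t$. We write $\E_u$ for expectation given $u_0=u$.

Set $V(u)=(1+\|u\|_\Hb^2)^{\beta_0}\exp(\eta_0\|\operatorname{curl}u\|_{L^2}^2)$, with $\beta_0$ large and $\eta_0>0$ small. We rely on the following results.

\begin{proposition}[\cite{BBPS1,BBPS2,BBPS3}]\label{prop:known}
Under Assumption \ref{ass}:
\begin{enumerate}[label=(\roman*)]
\item The measure $\mu$ has full support, $\int V^2\dd\mu<\infty$, and $\E_uV(u_t)\le Ce^{-t}V(u)+C$. For all $C_0,T>0$,
\[
\E_u\Big[\exp\Big(C_0\int_0^T\|\nabla u_t\|_{L^\infty}\dd t\Big)\sup_{0\le t\le T}V(u_t)\Big]\lesssim_{C_0,T}V(u).
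\]
\item Let $\kappa=0$, $x_t=\phi_{0,t}(x_0)$ and $v_t=A_t(x_0)v_0/|A_t(x_0)v_0|$. The projective process $(u_t,x_t,\pm v_t)$ has a unique stationary measure. For continuous $\psi$ with $|\psi|\le V$ and any initial state, $\E\psi(u_t,x_t,\pm v_t)$ is within $CV(u_0)e^{-ct}$ of the stationary mean of $\psi$. The stationary mean of $h=\langle v,\nabla u(x)v\rangle$ is the Lyapunov exponent $\lambda_1>0$.
\item For continuous mean-zero $\psi$ on $\T^2\times\T^2$, uniformly in $\kappa$,
\[
\iint\big|\E_u\psi(\phi_{0,t}z,\phi_{0,t}z')\big|\dd z\dd z'\lesssim V(u)e^{-ct}\|\psi\|_{L^\infty}.
\]
\item For $\kappa>0$, $\E\|\tE\,b\circ\phi_{t,0}\|_{L^2}^2\lesssim\kappa^{-2}e^{-ct}$.
\end{enumerate}
\end{proposition}

Part (i) and the geometric ergodicity in (ii) are proved in \cite{BBPS2}; see Lemma 3.7 there for the moment bound. The positivity of $\lambda_1$ is the main result of \cite{BBPS1}. Parts (iii) and (iv) are the uniform two-point ergodicity and the enhanced dissipation theorems of \cite{BBPS3}.

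Let $f$ be bounded with mean zero. Taking $\psi=e^{ik\cdot(z-z')}$ in (iii) bounds the second moment of each Fourier coefficient of $f\circ\phi_{t,0}$ by $CV(u)e^{-ct}\|f\|_{L^\infty}^2$. We use this for $|k|\le e^t$, and conservation of the $L^2$ norm for larger $k$, to obtain
\begin{equation}\label{eq:mix}
\E_u\|f\circ\phi_{t,0}\|_{H^{-1}}^2\lesssim V(u)e^{-ct}\|f\|_{L^\infty}^2 .
\end{equation}

\subsection{The stationary scalar}\label{sec:scalar}

The unforced equation has solution operator $S_{t,s}f=\tE\,f\circ\phi_{t,s}$ for $s\le t$. By \eqref{eq:mix}, the integral
\[
g^\kappa_t=\int_{-\infty}^tS_{t,s}b\dd\beta_s
\]
converges in mean square in $H^{-1}$ and defines a stationary solution. We put $g^\kappa=g^\kappa_0$. For $\kappa>0$ the pair $(u_0,g^\kappa)$ has law $\mu^\kappa$, and by \cite{BBPS4}
\begin{equation}\label{eq:balance}
2\kappa\,\E\|\nabla g^\kappa\|^2_{L^2}=\|b\|_{L^2}^2 .
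\end{equation}
By dominated convergence, $g^\kappa\to g^0$ in mean square in $H^{-1}$. So the limit measure $\mu^0$ of \cite{BBPS4} is the law of $(u_0,g^0)$; compare \cite{BFPS}. With $a$ as in \eqref{eq:a}, the variable $g^\kappa_\ell(K)$ is centered Gaussian given $(u,x)$, with variance
\begin{equation}\label{eq:var}
\Sigma_\ell=\int_0^\infty\big(\tE a(s)\big)^2\dd s\le\|b\|_{L^\infty}\|K\|_{L^1}\,\tE\int_0^\infty|a(s)|\dd s .
\end{equation}

\subsection{Moment bounds for the linearized flow}

The process $(u_t,x_t,v_t)$ on $\Hb\times\T^2\times\Sph^1$ is Feller. Since $\Sph^1$ is compact, it has a stationary measure $\mathfrak m$ with marginal $\mu\times\mathrm dx$. We work with the two-sided stationary process, with filtration $\mathscr F_t$ and measure-preserving shifts $\Theta^t$. Since the flow preserves area, $x=x_0$ is uniform and independent of $(u,\tW)$. Write $A_t=A_t(x)$ and $A_{s,t}=A_tA_s^{-1}$, and set
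\[
h_t=\langle v_t,\nabla u_t(x_t)v_t\rangle,\qquad U_t=\int_0^th_s\dd s=\log|A_tv_0|,\qquad n_t=v_t^\perp ,
\]
\[
M_t=1+\|\nabla u_t\|_{L^\infty}+\|\nabla^2u_t\|_{L^\infty},\qquad Z(z,\xi)=\sup_{t\ge0}\frac{\|A_t(z)\|}{|A_t(z)\xi|}\quad(\xi\in\Sph^1),
\]
\[
Z_t=Z(x,v_0)\circ\Theta^t,\qquad j_t=M_tZ_t^2e^{-U_t},\qquad J=\int_0^\infty j_t\dd t,\qquad J_t=J\circ\Theta^t .
\]
Thus $Z(z,\xi)$ is large when $\xi$ is close to the stable direction at $z$. The quantity $J$ will control the nonlinearity of the flow.

Since $\det A_t=1$, the number $\vartheta_t=\langle A_tn_0,A_tv_0\rangle/|A_tv_0|^2$ satisfies
\begin{equation}\label{eq:tri}
A_t(n_0-\vartheta_tv_0)=e^{-U_t}n_t,\qquad
\dot\vartheta_t=e^{-2U_t}\big\langle(\nabla u_t+\nabla u_t^\top)(x_t)n_t,v_t\big\rangle .
\end{equation}

\begin{lemma}\label{lem:mom}
There is $q\in(0,1)$ such that, for the process started from any state $(u,x_0,v_0)$,
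\[
\E e^{-qU_t}\lesssim V(u)e^{-ct},\qquad \E Z_0^q+\E J^q\lesssim V(u).
\]
\end{lemma}

\begin{proof}
For $\kappa=0$, Proposition \ref{prop:known}(ii) gives $\E U_T\ge\lambda_1T-C_1V(u)$, with $C_1$ independent of $T$. By Gr\"onwall's inequality and (i), diffusion changes $\E U_T$ by at most $C_T\sqrt\kappa\,V(u)$. This is at most $C_1V(u)$ if $\kappa_0$ is small in terms of $T$. For $q\le1$ we have $e^{-qU}\le1-qU+q^2e^{2|U|}$ and $e^{-qU}\le1+qe^{2|U|}$. Hence, by (i),
\[
\E\big[e^{-qU_T}(1+8C_1qV(u_T))\big]\le1-q\lambda_1T+2C_1qV(u)+8C_1q\big(Ce^{-T}V(u)+C\big)+C_Tq^2V(u).
\]
Fix $T$ large and then $q$ small. The right side is then at most
\[
1-q+4C_1qV(u)\le(1-q)\big(1+8C_1qV(u)\big).
\]
Iterating, and using (i) between multiples of $T$, proves the first bound.

By \eqref{eq:tri},
\[
Z_0\le\sup_{t\ge0}\big(1+e^{-2U_t}+|\vartheta_t|\big)\le2+4\int_0^\infty M_te^{-2U_t}\dd t .
\]
Let $D_i=\big(\sup_{[i,i+1]}M\big)\exp\big(5\int_i^{i+1}\|\nabla u_t\|_{L^\infty}\dd t\big)$, so that $\E D_i\lesssim V(u)$. Then
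\[
Z_0\le2+4\sum_{i\ge0}D_ie^{-2U_i},\qquad \sup_{t\in[i,i+1]}j_t\le D_iZ_i^2e^{-U_i}.
\]
Raise the first bound to a small power and apply H\"older's inequality to each term. This gives the moment of $Z_0$, and by the Markov property and (i) the same bound for each $Z_i$. The second bound then gives the moment of $J$ in the same way. By Jensen's inequality, all three estimates survive when $q$ is decreased.
\end{proof}

In particular, the limit of $U_t/t$ as $t\to\pm\infty$, which exists by Birkhoff's theorem, is almost surely positive.

\subsection{Occupation times}

The next argument is a moment version of a classical bound for renewal functions with stationary increments \cite{Kap}.

\begin{lemma}\label{lem:occ}
Let $w(L)=|\{t\in\R:|U_t-L|\le1\}|$. Then $\sup_{L\in\R}\|w(L)\|_p\lesssim_p1$ for all $p>1$.
\end{lemma}

\begin{proof}
Let $\bar w=|\{t:|U_t|\le2\}|$. Lemma \ref{lem:mom} and stationarity give $\Pb(|U_t|\le r)\lesssim e^{qr-c|t|}$. By Minkowski's inequality, $\|\bar w\|_p\lesssim_p1$ and each $\|w(L)\|_p$ is finite. If $|U_t-L|\le1$, then $w(L)\le\bar w\circ\Theta^t$. Since $U_t\circ\Theta^{-t}=-U_{-t}$,
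\[
\E w(L)^p\le\int_\R\E\big[\one_{|U_t-L|\le1}\,\bar w^{p-1}\circ\Theta^t\big]\dd t=\E\big[w(-L)\bar w^{p-1}\big]\le\|w(-L)\|_p\|\bar w\|_p^{p-1}.
\]
Apply this to whichever of $\pm L$ gives the larger norm. It follows that $\|w(\pm L)\|_p\le\|\bar w\|_p$.
\end{proof}

For $R\ge2$ and $L=\log(1/\ell)$, let $\mathcal N=|\{t\ge0:1/R\le\ell\|A_t\|\le1\}|$. Since $e^{U_t}\le\|A_t\|\le Z_0e^{U_t}$, we have $\mathcal N\le\sum_{i\ge0}w(L-i)\one_{i\le\log(RZ_0)}$. Lemmas \ref{lem:mom} and \ref{lem:occ} and H\"older's inequality give
\begin{equation}\label{eq:N}
\|\mathcal N\|_2\lesssim\log R .
\end{equation}

\subsection{Backward images of small discs}

The following is a quantitative form of a Pesin chart. For $0\le s\le t$, lifting to $\R^2$, put
\[
\delta_s(y)=\phi_{t,s}(x_t+e^{-U_t}y)-x_s .
\]
For a quantity $F_s$ we use the weighted size $[F]_s=Z_s^{-1}e^{U_s}|F_s|$.

\begin{lemma}\label{lem:chart}
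For $|y|\le1/(8J)$ and $0\le s\le t$,
\[
[\delta]_s\le2|y|,\qquad[D\delta]_s\le2,\qquad[D^2\delta]_s\le8J,\qquad|D\delta_0(y)n_t|\ge1-4Z_0J|y| .
\]
\end{lemma}

\begin{proof}
The noise cancels in $\delta$. Variation of constants gives
\begin{equation}\label{eq:voc}
\delta_s=e^{-U_t}A_{s,t}^{-1}y-\int_s^tA_{s,r}^{-1}\big(u_r(x_r+\delta_r)-u_r(x_r)-\nabla u_r(x_r)\delta_r\big)\dd r .
\end{equation}
We have $\|A_{s,r}^{-1}\|=\|A_{s,r}\|\le Z_se^{U_r-U_s}$. Hence \eqref{eq:voc} and its derivatives in $y$ give
\[
[\delta]_s\le|y|+\int_s^tj[\delta]^2,\qquad
[D\delta]_s\le1+\int_s^tj[\delta][D\delta],\qquad
[D^2\delta]_s\le\int_s^tj\big([D\delta]^2+[\delta][D^2\delta]\big).
\]
The first inequality implies $[\delta]_s\le|y|/(1-J|y|)\le2|y|$. Then $\int_0^tj[\delta]\le1/4$, and Gr\"onwall's inequality gives the next two bounds. Finally, $\|D\delta_0-e^{-U_t}A_t^{-1}\|\le Z_0\int_0^tj[\delta][D\delta]\le4Z_0J|y|$, while $e^{-U_t}A_t^{-1}n_t=n_0-\vartheta_tv_0$ has length at least $1$.
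\end{proof}

\section{Proof of the absence of anomalous scaling}

The main estimate of the paper is the following. Write
\[
\|K\|_*=\sup_y(1+|y|)^4\big(|K(y)|+|\nabla K(y)|\big),\qquad\|X\|_{\exp}=\inf\{r>0:\E e^{|X|/r}\le2\}.
\]

\begin{proposition}\label{prop:main}
If $\int K=0$, then for every $\ell>0$ the function \eqref{eq:a} satisfies
\[
\Big\|\int_0^\infty|a(s)|\dd s\Big\|_{\exp}\lesssim\|K\|_* .
\]
\end{proposition}

By \eqref{eq:var}, Jensen's inequality and the bound $\E e^{c|g_\ell^\kappa(K)|}\le2\E e^{c^2\Sigma_\ell/2}$, this implies
\begin{equation}\label{eq:exp}
\|g^\kappa_\ell(K)\|_{\exp}\lesssim\|K\|_* ,
\end{equation}
which contains the upper bound in Theorem \ref{thm:A}(a). We prove the proposition in Sections \ref{sec:fil} and \ref{sec:upper}. The rest of the theorem is proved in Sections \ref{sec:lower} and \ref{sec:diss}.

\subsection{Mixing of filaments}\label{sec:fil}

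\begin{definition}
A $C^2$ map $\Psi:B_2\to\T^2$ is \emph{$R$-regular} if there is a unit vector $n$ such that $\|D\Psi\|\le1$, $\|D^2\Psi\|\le1$ and $|D\Psi\,n|\ge1/R$ on $B_2$.
\end{definition}

\begin{lemma}\label{lem:filament}
Let $R\ge2$, and let $f\in C^1(\T^2)$ be $\mathscr G_0$-measurable with $\|f\|_{L^\infty}\le1$. There is a function $\cM_f\ge0$ on $\T^2$, determined by $(u,\tW)$, with
\[
\E\big[\|\cM_f\|_{L^2}^2\,\big|\,\mathscr G_0\big]\lesssim R^4V(u_0)\|f\|_{H^{-1}}^c
\]
and with the following property. Let $t\ge0$, $\ell\in(0,1]$, and $K\in C^1_c(B_1)$ with $\|K\|_{C^1}\le1$. Put $\Psi_x(y)=\phi_{t,0}(\phi_{0,t}(x)+\ell y)$. Then
\begin{equation}\label{eq:fil}
\int_{\{x:\ \Psi_x\text{ is $R$-regular}\}}\Big|\int K\,f\circ\Psi_x\dd y\Big|\dd x\le\int_{\T^2}\cM_f(z)\,\one_{1/R\le\ell\|A_t(z)\|\le1}\dd z .
\end{equation}
\end{lemma}

Note that $\cM_f$ does not depend on $t$ or $\ell$, and that $K$ need not have mean zero.

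\begin{proof}
Let $\Psi=\Psi_x$ be $R$-regular, with unit vector $n$. At $z=\Psi(y)$ we have $A_t(z)D\Psi(y)=\ell\,\mathrm{Id}$, so the indicator in \eqref{eq:fil} equals $1$ there. For fixed $y$ the map $x\mapsto\Psi_x(y)$ preserves area. It is therefore enough to construct $\cM_f$ so that
\[
\Big|\int K\,f\circ\Psi\dd y\Big|\le\fint_{B_1}\cM_f(\Psi(y))\dd y
\]
for every such $\Psi$. Assume $f\ne0$ and choose a dyadic $\Lambda_0\approx\|f\|_{H^{-1}}^{-1/4}$. Then $\|\pi_{\le\Lambda_0}f\|_{L^\infty}\lesssim\Lambda_0^2\|f\|_{H^{-1}}\lesssim\|f\|_{H^{-1}}^{1/2}$. Now fix a dyadic $\Lambda>\Lambda_0$, and put
\[
f_\Lambda=\pi_\Lambda f,\qquad\rho=\Lambda^{-2/3},\qquad\epsilon=\Lambda^{-q/12},\qquad\theta=\epsilon\Lambda^{-1/3}.
\]

\emph{Step 1: very high frequencies.} Suppose $\Lambda\ge\ell^{-3}$. Write $f_\Lambda=\operatorname{div}F$ with $\|F\|_{L^\infty}\lesssim1/\Lambda$. Since $\det D\Psi=\ell^2$ is constant, $f_\Lambda\circ\Psi=\operatorname{div}\big((D\Psi)^{-1}F\circ\Psi\big)$ and $\|(D\Psi)^{-1}\|\le\ell^{-2}$. Integration by parts gives $|\int K\,f_\Lambda\circ\Psi|\lesssim\ell^{-2}/\Lambda\le\Lambda^{-1/3}\le\epsilon$.

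\emph{Step 2: reduction to segments.} Suppose $\Lambda<\ell^{-3}$, and let
\[
\cR(z,\omega)=\fint_{-1}^1f_\Lambda(z+\tau\omega)\dd\tau,\qquad\omega\in\R^2 .
\]
For $|\tau|\le1$, translating $K$ by $\tau\rho n$ changes it by $O(\rho)$ in $L^1$. Also $\Psi(y+\tau\rho n)=z+\tau\omega+O(\rho^2)$, where $z=\Psi(y)$ and $\omega=\rho D\Psi(y)n$. Since $\|\nabla f_\Lambda\|_{L^\infty}\lesssim\Lambda$ and $\Lambda\rho^2=\Lambda^{-1/3}$,
\begin{equation}\label{eq:seg}
\Big|\int K\,f_\Lambda\circ\Psi\dd y\Big|\lesssim\Lambda^{-1/3}+\int_{B_1}|\cR(z,\omega)|\dd y .
\end{equation}
Here $\rho/R\le|\omega|\le\rho$. Moreover $A_t(z)\omega=\rho\ell n$ and $\|A_t(z)\|\ge1/(R\ell)$, so
\begin{equation}\label{eq:stable}
\frac{|A_t(z)\omega|}{\|A_t(z)\|\,|\omega|}\le R^2\ell^2\le R^2\Lambda^{-2/3}\le R^2\theta .
\end{equation}

\emph{Step 3: discretization.} Let $\rho_i$ run over the $O(\epsilon^{-1}\log R)$ numbers $\rho(1+\epsilon)^{-i}$ in $[\rho/2R,\rho]$. Let $\xi_m$ be equally spaced unit vectors, with spacing between $\theta/2$ and $\theta$. Multiplying $\omega$ by a factor $1+O(\epsilon)$ changes $\cR(z,\omega)$ by $O(\epsilon)$, because $f_\Lambda$ is bounded. Rotating $\omega$ by an angle at most $\theta$ changes it by $O(\Lambda\rho\theta)=O(\epsilon)$. So $\cR(z,\omega)=\cR(z,\rho_i\xi_m)+O(\epsilon)$ for some $i$ and some $\xi_m$ within $\theta$ of $\omega/|\omega|$. By \eqref{eq:stable}, this $\xi_m$ satisfies $Z(z,\xi_m)\ge1/(2R^2\theta)$. Hence $|\cR(z,\omega)|\le C\epsilon+\cM_\Lambda(z)$, where
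\[
\cM_\Lambda(z)^2=\sum_{i,m}|\cR(z,\rho_i\xi_m)|^2\,\one_{Z(z,\xi_m)\ge1/(2R^2\theta)} .
\]

\emph{Step 4: averaging over directions.} The first factor in each term is $\mathscr G_0$-measurable. By Lemma \ref{lem:mom}, the indicator has conditional expectation at most $CV(u_0)(R^2\theta)^q$. The map $f_\Lambda\mapsto\cR(\cdot,\omega)$ is the Fourier multiplier $\sin(k\cdot\omega)/(k\cdot\omega)$, and for $|k|\ge\Lambda/2$,
\[
\sum_m\min\big(1,|\rho_ik\cdot\xi_m|^{-2}\big)\lesssim1+\frac1{\rho_i|k|\theta}\lesssim\frac R\epsilon .
\]
Plancherel's theorem therefore gives
\[
\E\big[\|\cM_\Lambda\|_{L^2}^2\,\big|\,\mathscr G_0\big]\lesssim V(u_0)(R^2\theta)^q\,\frac{\log R}\epsilon\,\frac R\epsilon\lesssim R^4V(u_0)\Lambda^{-q/6}.
\]
The function $\cM_f=C\|f\|_{H^{-1}}^{1/2}+C\sum_{\Lambda>\Lambda_0}(\Lambda^{-q/12}+\cM_\Lambda)$ has the required properties.
\end{proof}

Apply the lemma to $f=b\circ\phi_{0,-s}/\|b\|_{L^\infty}$, with $s\ge0$. Integrate \eqref{eq:fil} in $t$, and use the Cauchy--Schwarz inequality, \eqref{eq:N} and \eqref{eq:mix}. Shifting the integrand at time $t$ by $\Theta^{-t}$, we obtain
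\begin{equation}\label{eq:late}
\E\int_0^\infty\one\big\{\phi_{0,-t}(x+\ell\,\cdot)\text{ is $R$-regular}\big\}\,|a(t+s)|\dd t\lesssim R^3e^{-cs}.
\end{equation}

\subsection{Upper bound at all scales}\label{sec:upper}

Until the end of the next proof, $K\in C^1_c(B_1)$ satisfies $\|K\|_{C^1}\le1$ and $\int K=0$. Given $R\ge2$, let $r_R=1/(100R^2)$, assume $\ell<r_R/e$, and put $L=\log(1/\ell)$. The \emph{reference times} and the \emph{good} reference times are
\[
\cT=\{t\ge0:r_R/e\le\ell e^{-U_{-t}}\le r_R\},\qquad\cT_R=\{t\in\cT:Z_{-t}\le R,\ J_{-t}\le R\}.
\]
By stationarity and Lemma \ref{lem:occ}, every random variable $F\ge0$ satisfies
\begin{equation}\label{eq:palm}
\E\int_\cT F\circ\Theta^{-t}\dd t\le\E\big[F\,w(L+\log r_R)\big]\lesssim\|F\|_2 .
\end{equation}
Let $\eta$ be a continuous probability density on $\R$, bounded by $2$ and supported in $[\log r_R-1,\log r_R]$. The function $t\mapsto-U_{-t}$ has derivative $h_{-t}$ and runs from $0$ to $\infty$. Hence
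\begin{equation}\label{eq:one}
1=\int_\cT\eta(-U_{-t}-L)\,h_{-t}\dd t\qquad\text{almost surely.}
\end{equation}
Multiply \eqref{eq:one} by the indicator of an event $\cB$ and apply the Cauchy--Schwarz inequality. Then use \eqref{eq:palm}, first with $F=h_0^2$ and then with $F=\one_{\max(Z_0,J)>R}$. This gives
\begin{equation}\label{eq:event}
\Pb(\cB)^2\lesssim\E\big[\one_\cB|\cT|\big]\lesssim\E\big[\one_\cB|\cT_R|\big]+R^{-q/2}.
\end{equation}

For $t\in\cT_R$, apply Lemma \ref{lem:chart} on the time interval $[-t,0]$. It shows that $\phi_{0,-t}(x+\ell\,\cdot)$ is $600R^2$-regular. Since $\int K=0$ and $b$ is Lipschitz, it also shows that
\begin{equation}\label{eq:early}
|a(t-s)|\lesssim r_R\,j_s\circ\Theta^{-t}\quad\text{for }0\le s\le t,\qquad\text{so}\qquad\int_0^t|a(s)|\dd s\lesssim1 .
\end{equation}
By \eqref{eq:late}, for $T\ge0$,
\begin{equation}\label{eq:late2}
\E\int_{\cT_R}\int_{t+T}^\infty|a(s)|\dd s\dd t\lesssim R^6e^{-cT}.
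\end{equation}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:main}}]
Let $\cB=\{\int_0^\infty|a|>C_1(1+T)\}$ with $C_1$ large. The function $a$ is bounded. So by \eqref{eq:early}, on $\cB$ we have $\int_{t+T}^\infty|a|\ge1$ for every $t\in\cT_R$. By \eqref{eq:event} and \eqref{eq:late2},
\[
\Pb(\cB)^2\lesssim R^6e^{-cT}+R^{-q/2}.
\]
If instead $\ell\ge r_R/e$, the periodization of $\ell^{-2}K(\cdot/\ell)$ has $H^1$ norm $O(R^4)$. Then \eqref{eq:mix} gives $\E|a(s)|\lesssim R^4e^{-cs}$, and so $\Pb(\cB)\lesssim R^4e^{-cT}$. In either case, the choice $R=2e^{c'T}$ with $c'$ small yields $\Pb(\cB)\lesssim e^{-cT}$. This proves the proposition for $K$ supported in $B_1$.

For general $K$, use a dyadic partition of unity and correct the means of the pieces by a telescoping series of bumps. This writes $K=\sum_{i\ge0}4^{-i}K_i(2^{-i}\cdot)$, where $K_i\in C^1_c(B_1)$, $\int K_i=0$ and $\|K_i\|_{C^1}\lesssim2^{-i}\|K\|_*$. The triangle inequality completes the proof.
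\end{proof}

\subsection{Lower bound in the inertial range}\label{sec:lower}

As in \cite{CR2}, the lower bound comes from the flux of $L^2$ mass. The moment bounds just proved make the argument work at every radius. It completes the proof of Theorem \ref{thm:A}(a), since the symbol of $\pi_N$ is close to $1$ near $|k|=N$.

\begin{lemma}\label{lem:lower}
Fix $\theta\in(0,1/8)$ and let $\mathcal E_N=\sum_{||k|-N|\le2\theta N}|\hat g^\kappa(k)|^2$. Then $\E\mathcal E_N\ge c_\theta$ for all real $N$ with $C_\theta\le N\le c_\theta\kappa^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume $\kappa>0$, since $g^\kappa\to g^0$. Write $g=g^\kappa$ and $u=u_0$. Let $m$ be a smooth radial cutoff equal to $1$ on $B_{1-\theta}$ and to $0$ outside $B_{1+\theta}$, and let $m_N$ be the multiplier $m(k/N)$. It\^o's formula and stationarity give
\[
\langle b,m_Nb\rangle=\E\big\langle[m_N,u\cdot\nabla]g,g\big\rangle+2\kappa\,\E\langle\nabla g,m_N\nabla g\rangle .
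\]
The left side tends to $\|b\|_{L^2}^2$ as $N\to\infty$. The last term is $O(\kappa N^2)$ by \eqref{eq:exp}. The commutator term is bounded by the expectation of
\[
\sum_{k,l}\big|m(k/N)-m(l/N)\big|\,|l|\,|\hat u(k-l)|\,|\hat g(k)|\,|\hat g(l)| .
\]
In a nonzero term with $|k-l|\le\theta N$, both frequencies lie in the annulus defining $\mathcal E_N$, and the first two factors have product $O(|k-l|)$. In every other nonzero term, $N+|k|+|l|\lesssim|k-l|$. Since $\sum_k|k|^2|\hat u(k)|\lesssim\|u\|_\Hb$, Young's inequality bounds the sum by
\[
C\|u\|_\Hb\big(\mathcal E_N+N^{-1/2}\|g\|_{H^{-1/4}}^2\big).
\]
By \eqref{eq:exp}, all moments of $\mathcal E_N$ and of $\|g\|_{H^{-1/4}}$ are bounded. So in the stated range,
\[
c\le\E\big[\|u\|_\Hb\mathcal E_N\big]\le(\E\mathcal E_N)^{1/2}\big(\E\|u\|_\Hb^2\mathcal E_N\big)^{1/2}\lesssim(\E\mathcal E_N)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:Ons}}]
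Theorem \ref{thm:A}(a) and the Paley--Zygmund inequality give $\Pb(\|\pi_Ng^0\|_{L^2}\ge c)\ge c$ for all large $N$. Hence $\Pb(g^0\in B^0_{2,c})<1$. The space $B^0_{2,c}$ is the closure of $L^2$ in the interpolation space $(H^{-1},H^1)_{1/2,\infty}$, so it is preserved by composition with $\phi_{t,0}$ and with its inverse. Since $g^0_t-g^0_0\circ\phi_{t,0}\in L^2$, the event $\{g^0\in B^0_{2,c}\}$ is invariant under the time shift of $(u,\beta)$. This shift is ergodic, being the product of an ergodic flow and a mixing flow. So the event has probability zero.
\end{proof}

\subsection{Structure functions and dissipation}\label{sec:diss}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:A}(b) and (c)}]
Let $p\ge2$, and let $N_\kappa\approx\kappa^{-1/2}$ be dyadic. Split $g^\kappa=g^\flat+g^\sharp$ with $g^\flat=\pi_{\le N_\kappa}g^\kappa$. By \eqref{eq:balance}, $\|\pi_Ng^\kappa(x)\|_2\lesssim(N\sqrt\kappa)^{-1}$. Interpolating with \eqref{eq:exp} and summing over $N>N_\kappa$ gives the first bound below. The second follows from \eqref{eq:exp} applied to $\nabla K_\pi$, summed over $N\le N_\kappa$:
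\begin{equation}\label{eq:split}
\|g^\sharp(x)\|_p\lesssim_p1,\qquad\sqrt\kappa\,\|\nabla g^\flat(x)\|_p\lesssim_p1 .
\end{equation}

For (b), consider $g^\flat(x+\ell\xi)-g^\flat(x)$. Its test function has bounded $L^1$ norm, and its function $a$ is a sum of contributions $a_N$ from the blocks $N\le N_\kappa$. Proposition \ref{prop:main} gives $\|\int|a_N|\|_{\exp}\lesssim\min(1,N\ell)$. Indeed, for $N\ell\le1$ we apply it to $K_\pi(\cdot-N\ell\xi)-K_\pi$, and otherwise to the two points separately. By \eqref{eq:var}, the conditional variance has $\|\cdot\|_{\exp}$ norm $O(\log(\ell/\sqrt\kappa))$. With \eqref{eq:split}, this proves the upper bound.

For the lower bound, note that $\fint_{\Sph^1}|e^{i\ell k\cdot\xi}-1|^2\dd\xi\ge c$ when $\ell|k|\ge1$. Summing the lower bound in (a) over the shells with $N\ell\ge2$ bounds the second moment below by $c\log(\ell/\sqrt\kappa)$. Jensen's inequality gives the higher moments.

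For (c), let $D=\exp\int_0^1\|\nabla u_t\|_{L^\infty}\dd t$. Then $\|\nabla S_{1,s}f\|_{L^p}\le D\|\nabla f\|_{L^p}$ for $s\in[0,1]$. The Bismut--Elworthy--Li formula \cite{EL}, applied to the backward diffusion with $u$ fixed, gives
\[
\sqrt\kappa\,|\nabla S_{1,0}f|\lesssim D\big(\tE\,f^2\circ\phi_{1,0}\big)^{1/2},\qquad\text{so}\qquad\sqrt\kappa\,\|\nabla S_{1,0}f\|_{L^p}\lesssim D\|f\|_{L^p}.
\]
Apply these bounds to $g^\kappa_1=S_{1,0}g^\flat+S_{1,0}g^\sharp+\int_0^1S_{1,s}b\dd\beta_s$, using the last one for $g^\sharp$. By \eqref{eq:split}, H\"older's inequality and stationarity, $\sqrt\kappa\|\nabla g^\kappa(x)\|_p\lesssim_p1$. The lower bound follows from \eqref{eq:balance}.
\end{proof}

\section{The scaling limit}

This section proves Theorem \ref{thm:B}. Here $x_t,v_t,U_t$ and the quantities built from them always refer to $\kappa=0$. We first identify the limiting shape of the filament, and then prove a renewal theorem for its length and direction. Diffusion is restored in Section \ref{sec:kappa}.

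We choose $\mathfrak m$ as follows. By Proposition \ref{prop:known}(ii), the projective process converges in total variation from every state. The process $z_t=(u_t,x_t,v_t)$ is a double cover of it, so each discrete-time skeleton of $z_t$ has at most two ergodic stationary measures. The Markov semigroup permutes these. It therefore fixes them, since each of its elements is a square. Let $\mathfrak m$ be one of them.

Every skeleton is then ergodic for $\mathfrak m$. By the convergence of the projective process, its long-time transition probabilities from $\mathfrak m$-almost every state are not singular with respect to $\mathfrak m$. Hence $(z_i)_{i\in\mathbb N}$ is an aperiodic positive Harris chain on an absorbing set of full measure. Let $\mathfrak n$ be the law of $n_0$.

\subsection{The stable curve}

The curve below is the stable manifold of $x$ in its affine parametrization; compare \cite{KK}.

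\begin{lemma}\label{lem:curve}
Almost surely there is a continuous $\gamma:\R\to\T^2$ such that, locally uniformly in $y\in\R^2$,
\[
\operatorname{dist}\big(\phi_{t,0}(x_t+e^{-U_t}y),\,\gamma(n_t\cdot y)\big)\to0\qquad\text{as }t\to\infty .
\]
Moreover, $\phi_{0,s}(\gamma(\tau))=(\gamma\circ\Theta^s)(e^{-U_s}\tau)$.
\end{lemma}

\begin{proof}
Constants in this proof may be random. We have $U_t=\lambda_1t+o(t)$, and the Borel--Cantelli lemma gives $M_tZ_t=e^{o(t)}$. So $j_t\lesssim e^{-3\lambda_1t/4}$. First let $|y|\le1/(8J)$. Since $A_{s,t}^{-1}v_t=e^{U_s-U_t}v_s$, differentiating \eqref{eq:voc} gives
\[
[D\delta\,v_t]_s\le e^{2(U_s-U_t)}+\int_s^tj[\delta][D\delta\,v_t] .
\]
By Gr\"onwall's inequality,
\begin{equation}\label{eq:trans}
|D\delta_0(y)v_t|\lesssim e^{-2U_t}+\int_0^tj_re^{2(U_r-U_t)}\dd r\lesssim e^{-\lambda_1t/2}.
\end{equation}
It remains to show that $\gamma_t(\tau)=\phi_{t,0}(p_t)$ converges, where $p_t=x_t+\tau e^{-U_t}n_t$ and $|\tau|\le1/(8J)$. We have $\partial_t\gamma_t=D\phi_{t,0}(p_t)(\dot p_t-u_t(p_t))$ and $D\phi_{t,0}(p_t)=e^{U_t}D\delta_0(\tau n_t)$. By \eqref{eq:tri},
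\[
\dot p_t-u_t(p_t)=-\tau\dot\vartheta_te^{U_t}v_t+O(M_t\tau^2e^{-2U_t}).
\]
So \eqref{eq:trans} and Lemma \ref{lem:chart} give $|\partial_t\gamma_t|\lesssim M_te^{-\lambda_1t/2}$, which is integrable.

For larger $y$, write $\phi_{t,0}=\phi_{s,0}\circ\phi_{t,s}$ and apply the result at time $s$. This covers $e^{-U_s}|y|\le1/(8J_s)$, that is, $|y|\le(8\int_s^\infty j)^{-1}$, and this radius tends to infinity with $s$. The same factorization proves the last assertion.
\end{proof}

\subsection{A renewal theorem for the stretching}

We use the Markov renewal theorem in the form of Alsmeyer \cite{Als}. Suppose that $(z_i,U_i)$ is a Markov random walk, driven by an aperiodic positive Harris chain with stationary law $\mathfrak m$, and with drift $\lambda_1>0$. Suppose it is \emph{non-arithmetic}: there are no $\theta\ne0$ and measurable $\psi$ of modulus one with
\begin{equation}\label{eq:arith}
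e^{\mathrm i\theta U_1}=\psi(z_1)/\psi(z_0)\qquad\text{almost surely.}
\end{equation}
Let $H(z,r)$ be measurable and continuous in $r$, with $\int\sum_{k\in\mathbb Z}\sup_{r\in[k,k+1]}|H(z,r)|\dd\mathfrak m<\infty$. Then for $\mathfrak m$-almost every $z$,
\begin{equation}\label{eq:MRT}
\lim_{L\to\infty}\E_z\sum_{i\ge0}H(z_i,L-U_i)=\frac1{\lambda_1}\iint H\dd r\dd\mathfrak m .
\end{equation}
We verify the hypothesis by a variant of the cross-ratio argument for length spectra \cite{Dal}.

\begin{lemma}
The walk $(z_i,U_i)$ is non-arithmetic.
\end{lemma}

\begin{proof}
Assume \eqref{eq:arith}. We may suppose that $\psi$ depends only on $(u,x,\pm v)$. Indeed, either $\mathfrak m$ charges only one of the two points $\pm v$, or it is symmetric and we replace $\psi$ by $\psi(v)\psi(-v)$ and $\theta$ by $2\theta$.

Given $(u_0,x_0)$, draw $v_0$ and $v'_0$ independently from the conditional law of $\mathfrak m$, and evolve them with the same velocity. Both $z_i$ and $z'_i$ have law $\mathfrak m$, and $|v_i\wedge v'_i|\le e^{-U_i-U'_i}\to0$. By Lusin's theorem, $\psi(z'_i)/\psi(z_i)\to1$ in probability. By \eqref{eq:tri},
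\[
e^{U_i'-U_i}\to X:=\big|\langle v_0',v_0\rangle+\vartheta_\infty\langle v'_0,n_0\rangle\big| ,
\]
and $X>0$ because $Z(x_0,v_0')<\infty$. Thus $X^{\mathrm i\theta}=\psi(z_0)/\psi(z_0')$. If $v_0'\ne\pm v_0$, this confines $\vartheta_\infty$ to a countable set determined by $(z_0,z_0')$. But the conditional law of $\vartheta_\infty$ has no atoms. Indeed, $\vartheta_\infty=\vartheta$ forces $Z=\infty$ in the direction $n_0-\vartheta v_0$, and by Lemma \ref{lem:mom} this has probability zero.

So $v'_0=\pm v_0$ almost surely, and the projective stationary measure is carried by the graph of a line field $E(u,x)$. For almost every $(u,x)$, the chain started at $E(u,x)$ stays on this graph. Since $A_i$ is invertible, the chain started at $E(u,x)^\perp$ never meets the graph. This contradicts convergence in total variation.
\end{proof}

\begin{lemma}\label{lem:renewal}
Let $F(r,n)$ be a random continuous function on $\R\times\Sph^1$ which vanishes for $r$ outside a fixed compact set and satisfies $\sup|F|\in L^2$. Then
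\[
\lim_{L\to\infty}\E\int_0^\infty F(U_t-L,n_t)\dd t=\frac1{\lambda_1}\E\iint F\dd r\dd\mathfrak n .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:occ}, both sides are bounded by $C\|\sup|F|\|_2$, uniformly in $L$. By density, we may take $F=XF_0$ with $F_0$ deterministic and $X$ bounded and $\mathscr F_T$-measurable. The times $t\le T$ contribute $o(1)$. By the Markov property, the others contribute $\E[X\,I(z_T,L-U_T)]$, where
\[
I(z,L)=\E_z\int_0^\infty F_0(U_t-L,n_t)\dd t .
\]
Applying \eqref{eq:MRT} to $H(z,r)=\E_z\int_0^1F_0(U_t-r,n_t)\dd t$ shows that $I(z,L)\to\lambda_1^{-1}\iint F_0\dd r\dd\mathfrak n$ for almost every $z$. By Lemma \ref{lem:occ}, $I(z_T,L-U_T)$ is bounded in $L^2$, so we may pass to the limit.
\end{proof}

\subsection{Convergence at $\kappa=0$}

We now define the limit. Let $\omega$ denote a path of $(z_t)_{t\in\R}$. The flow
\[
\hat\Theta^t(\omega,r)=(\Theta^t\omega,\,r-U_t)
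\]
preserves $\Pb\times\mathrm dr$. Call a function $\varpi(\omega,r)$ a \emph{weight} if $\int_\R\varpi\circ\hat\Theta^t\dd t=1$. A positive weight is $\varpi_0=e^{-r^2}/\int_\R e^{-(r-U_t)^2}\dd t$. The function $h_0\eta(r)$ is also a weight, for any compactly supported continuous probability density $\eta$.

Let $F$ be bounded and $\hat\Theta$-invariant, and let $\varpi$ be an integrable weight. Insert $1=\int\varpi_0\circ\hat\Theta^t\dd t$ into $\int F\varpi$ and change variables by $\hat\Theta^{-t}$. This shows that $\int F\varpi=\int F\varpi_0$. Hence $\mathbf Q=\lambda_1^{-1}\varpi_0\,(\Pb\times\mathrm dr)$ is a probability measure, and
\begin{equation}\label{eq:Q}
\int F\dd\mathbf Q=\frac1{\lambda_1}\E\Big[h_0\int\eta(r)F(\omega,r)\dd r\Big]\qquad\text{for every such }F\text{ and }\eta .
\end{equation}
Sample $(\omega,r)$ from $\mathbf Q$, a vector $n$ from $\mathfrak n$, and a two-sided Brownian motion $\beta$, all independently. Define
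\begin{equation}\label{eq:Gamma}
\Gamma(\tau)=\int_\R b\big(\phi_{0,s}(\gamma(e^r\tau))\big)\dd\beta_s,\qquad G(y)=\Gamma(n\cdot y),
\end{equation}
where test functions are applied under the stochastic integral. Thus $G(K)$ is conditionally Gaussian with variance $\Sigma^\infty(r,n)$, where
\[
\Sigma^T(r,n)=\int_{-T}^T\Big(\int K(y)\,b\big(\phi_{0,s}(\gamma(e^rn\cdot y))\big)\dd y\Big)^2\dd s .
\]
We will see that $\Sigma^\infty$ is finite. By Lemma \ref{lem:curve} it is $\hat\Theta$-invariant. Translating $\eta$ in \eqref{eq:Q} then shows that its law is unchanged when $K$ is replaced by $\rho^{-2}K(\cdot/\rho)$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:B} for $\kappa=0$}]
First let $K\in\mathcal S_0$ be compactly supported. By dilation we may assume that the support lies in $B_1$. Constants now depend on $K$. We have $\E e^{\mathrm ig^0_\ell(K)}=\E e^{-\Sigma_\ell/2}$. With $R$ and $\eta$ as in Section \ref{sec:upper}, identity \eqref{eq:one} and stationarity give
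\begin{equation}\label{eq:char}
\E e^{-\Sigma_\ell/2}=\E\Big[h_0\int_0^\infty\eta(U_t-L)\,e^{-\Sigma_\ell\circ\Theta^t/2}\dd t\Big],
\end{equation}
where
\[
\Sigma_\ell\circ\Theta^t=\int_{-\infty}^t\Big(\int K(y)\,b\big(\phi_{t,s}(x_t+\ell y)\big)\dd y\Big)^2\dd s .
\]
Restrict the last integral to $|s|\le T$. By the Cauchy--Schwarz inequality, \eqref{eq:palm}, \eqref{eq:early} and \eqref{eq:late2}, the square of the resulting error in \eqref{eq:char} is at most
\[
C\,\E\int_\cT\min\Big(1,\int_{|s-t|>T}|a(s)|\dd s\Big)\dd t\lesssim R^{-q/2}+R^6e^{-cT}+\Big\|\min\Big(1,\int_T^\infty j\Big)\Big\|_2 ,
\]
uniformly in $\ell<r_R/e$.

Now let $\ell\to0$, with $R$ and $T$ fixed. The smallest $t\ge0$ with $\eta(U_t-L)\ne0$ tends to infinity. By Lemma \ref{lem:curve}, the restricted integral equals $\Sigma^T(U_t-L,n_t)+o(1)$ almost surely, uniformly over such $t$. By Lemma \ref{lem:occ} the $o(1)$ may be dropped in \eqref{eq:char}. By Lemma \ref{lem:renewal}, what remains converges to
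\[
\frac1{\lambda_1}\E\Big[h_0\iint\eta(r)\,e^{-\Sigma^T(r,n)/2}\dd r\dd\mathfrak n\Big].
\]
Let $T\to\infty$, use \eqref{eq:Q}, and then let $R\to\infty$. We conclude that
\[
\E e^{-\Sigma_\ell/2}\to\iint e^{-\Sigma^\infty/2}\dd\mathbf Q\dd\mathfrak n .
\]
This applies to every multiple of $K$. Since $\E\Sigma_\ell$ is bounded, it follows that $\Sigma^\infty<\infty$ almost surely and that $g^0_\ell(K)\to G(K)$ in law.

By \eqref{eq:exp}, all moments converge. The same bound, with Fatou's lemma, extends these statements to all $K\in\mathcal S_0$ by approximation in $\|\cdot\|_*$. Translation invariance is inherited from $g^0_\ell$, because $x$ is uniform. Finally, $G\ne0$ by Theorem \ref{thm:A}(a).
\end{proof}

\subsection{Restoring the diffusivity}\label{sec:kappa}

Together with \eqref{eq:exp}, the next lemma completes the proof of Theorem \ref{thm:B}.

\begin{lemma}
For $K\in\mathcal S_0$, we have $\|g^\kappa_\ell(K)-g^0_\ell(K)\|_2\to0$ as $\ell\to0$ and $\kappa/\ell^2\to0$.
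\end{lemma}

\begin{proof}
We may again assume that $K$ is supported in $B_1$. Let $a^\kappa$ and $a^0$ be the functions \eqref{eq:a} for the two flows. The squared norm is at most $C\,\E\int_0^\infty|a^\kappa-a^0|$. By Proposition \ref{prop:main}, it suffices to show that this integral tends to zero in probability.

Let $\delta^\kappa_s(y)=\phi^\kappa_{t,s}(x_t+e^{-U_t}y)-x_s$ and $\Xi_s=\sqrt{2\kappa}(\tW_s-\tW_t)$. Then $\delta^\kappa$ satisfies \eqref{eq:voc} with the additional term
\[
\Xi_s-\int_s^tA_{s,r}^{-1}\nabla u_r(x_r)\,\Xi_r\dd r .
\]
This term does not depend on $y$. Its weighted size is at most $\epsilon:=\sqrt{2\kappa}\,e^{U_t}\,Y\circ\Theta^t$, where
\[
Y=\sup_{r\le0}e^{U_r}|\tW_r|+\int_{-\infty}^0M_re^{U_r}|\tW_r|\dd r<\infty\qquad\text{almost surely.}
\]
So the proof of Lemma \ref{lem:chart} applies to $\delta^\kappa$, with $|y|$ replaced by $|y|+\epsilon$. Subtracting the two integral equations and using Gr\"onwall's inequality also gives $[\delta^\kappa-\delta^0]_s\le2\epsilon$.

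Put $\iota=(\sqrt\kappa/\ell)^{1/2}$, which we may assume is at most $1$. Fix $\theta>0$ and let
\[
\cB=\Big\{\int_0^\infty|a^\kappa-a^0|>\theta\Big\}\cap\big\{\sqrt{2\kappa}\,Y\le\iota\ell\big\}.
\]
The second event has probability tending to one. On $\cB$, take $t\in\cT_R$ and apply the preceding paragraph on $[-t,0]$, where $\epsilon\le\iota r_R$. We find that both maps $\phi^\kappa_{0,-t}(x+\ell\,\cdot)$ and $\phi^0_{0,-t}(x+\ell\,\cdot)$ are $600R^2$-regular, that they differ by at most $\iota$, and that $\int_0^t|a^\kappa-a^0|\lesssim\iota$. By Gr\"onwall's inequality,
\[
\int_t^{t+T}|a^\kappa-a^0|\le(\iota+\sqrt\kappa)\,F_T\circ\Theta^{-t},\qquad F_T=CT\Big(1+\sup_{[-T,0]}|\tW|\Big)\exp\int_{-T}^0\|\nabla u_s\|_{L^\infty}\dd s .
\]
Beyond time $t+T$, estimate \eqref{eq:late} applies to each of the two flows. Thus \eqref{eq:event} and \eqref{eq:palm} give
\[
\Pb(\cB)^2\lesssim R^{-q/2}+\theta^{-1}\big(C_T(\iota+\sqrt\kappa)+R^6e^{-cT}\big).
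\]
Take the limit in $(\ell,\kappa)$, then let $T\to\infty$, and then let $R\to\infty$.
\end{proof}

\section{Exponential tails}

This section proves Theorem \ref{thm:C}. Large values of the scalar are produced when a small disc escapes stretching for a long time. We first bound the probability of this from below.

\subsection{Trapping a small disc}

\begin{lemma}\label{lem:trap}
There are $c_1,c_2>0$ such that the following holds for $T\ge1$. There are an event $\cH_T$ and a point $\bar x$, both determined by $(u_s)_{s\le0}$, such that $\Pb(\cH_T)\ge e^{-CT}$. On $\cH_T$ we have $\|u_0\|_\Hb\le1$ and
\[
b(\phi^0_{0,-s}(z))\ge c_1\qquad\text{for }0\le s\le T\text{ and }|z-\bar x|\le2c_2/T .
\]
If $T\le2\kappa^{-1/4}$, then also $\tE\,b(\phi^\kappa_{0,-s}(z))\ge c_1/2$ for these $s$ and $z$.
\end{lemma}

\begin{proof}
Choose a small disc $B(x_*,4\varrho)$ on which $b\ge c_1>0$. Consider the Markov process formed by the velocity, a particle, and its Jacobian matrix, at $\kappa=0$. Let
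\[
\mathcal K=\big\{(u,z,A):\|u\|_\Hb\le\epsilon,\ |z-x_*|\le\varrho,\ A\in SL_2(\R),\ \|A-\mathrm{Id}\|\le\tfrac12\big\}.
\]
We claim that there are $\epsilon\in(0,1)$ and $T_0,p_0>0$ with the following property. From any state in $\mathcal K$, with probability at least $p_0$, the process is in $\mathcal K$ at time $T_0$, and during $[0,T_0]$ it satisfies
\begin{equation}\label{eq:trapped}
\|u\|_\Hb\le C,\qquad\|A\|\le C,\qquad|z-x_*|\le2\varrho .
\end{equation}
Given $(z,A)$, there is a smooth velocity field, supported in $0<t<1$, which moves $z$ along a segment to $x_*$ and has Jacobian $A^{-1}$ along this path. Indeed, one uses a cut-off linear stream function and then a cut-off quadratic one. This field solves \eqref{eq:NS} with zero data and a suitable smooth force. By compactness, finitely many such forces bring every admissible $(z,A)$ close to $(x_*,\mathrm{Id})$.

Initial velocities of size $\epsilon$ change the state at time $1$ by $O(\epsilon)$. Afterwards the force vanishes, and a small velocity decays exponentially in $\Hb$. So at some fixed time $T_0$ we have $\|u\|_\Hb\le\epsilon/2$, while $(z,A)$ has moved by a further $O(\epsilon)$. Finally, the solution is a locally Lipschitz function of the data and of the stochastic convolution in $C([0,T_0];\Hb)$. The latter has full support among paths starting at zero, by Assumption \ref{ass}. This proves the claim.

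Start the particle at $x_*$ at time $-kT_0$, where $k=\lceil T/T_0\rceil$. Let $\cH_T$ be the event that the process lies in $\mathcal K$ at the times $-kT_0,\dots,-T_0,0$ and satisfies \eqref{eq:trapped} throughout. Then $\Pb(\cH_T)\ge\mu(\|u\|_\Hb\le\epsilon)\,p_0^k\ge e^{-CT}$. Let $\bar x$ be the position of the particle at time $0$.

On $\cH_T$, let $d_s=|\phi^\kappa_{0,-s}(z)-\phi^0_{0,-s}(\bar x)|$. Variation of constants and \eqref{eq:trapped} give
\[
d_s\le C|z-\bar x|+C\sqrt\kappa\,|\mathsf N_s|+C\int_0^sd_r^2\dd r .
\]
Here $\mathsf N$ is, for fixed $u$, a martingale with $\tE|\mathsf N_s|^2\lesssim s$. If $\kappa=0$ and $c_2$ is small, this gives $d_s\le4Cc_2/T\le\varrho$ on $[0,T]$. Now let $\kappa>0$ and $T\le2\kappa^{-1/4}$. By Doob's inequality, the second term stays below $\kappa^{1/3}$ outside an event of conditional probability $O(\kappa^{1/12})$. Since $T\kappa^{1/3}$ is small, we again have $d_s\le\varrho$ off this event. Both assertions follow once $\kappa_0$ is small.
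\end{proof}

\subsection{The one-point distribution}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:C}(b)}]
Let $L_\kappa=|\log\kappa|$. Given $(u,x)$, the variable $g^\kappa(x)$ is Gaussian with variance $\Sigma=\int_0^\infty|S_{0,-t}b(x)|^2\dd t$. The integrand is bounded. By Proposition \ref{prop:known}(iv), its integral over $t>T$ has mean $O(\kappa^{-2}e^{-cT})$. Hence
\[
\Pb(\Sigma>CT)\lesssim e^{-cT}\qquad\text{for }T\ge CL_\kappa .
\]
Taking $T=C(s+L_\kappa)$ gives the upper bound.

It also follows that $\E\Sigma^2\lesssim L_\kappa^2$, while $\E\Sigma\gtrsim L_\kappa$ by Theorem \ref{thm:A}(a). So $\Pb(\Sigma\ge cL_\kappa)\ge c$, which gives the lower bound for $s\le L_\kappa$. For $L_\kappa\le s\le\kappa^{-1/4}$, apply Lemma \ref{lem:trap} with $T=s$. On $\cH_T\cap\{|x-\bar x|\le c_2/T\}$ we have $\Sigma\ge cs$, and this event has probability at least $e^{-Cs}$. Therefore $\Pb(|g^\kappa(x)|>s)\ge e^{-Cs}$.
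\end{proof}

\subsection{Tails of the scaling limit}

We must show that the large value created in a trapped disc reaches arbitrarily small scales while occupying only $O(\log T)$ consecutive dyadic shells. Lemma \ref{lem:filament} allows this, because it holds conditionally on any past, however unlikely. We take $\kappa=0$.

Fix a smooth probability density $K$ supported in $B_1$, and write $a_\ell$ for the function \eqref{eq:a}. For an exponent $m$ chosen below, put $\ell'=\ell T^{-m}$. The variable $X_\ell=g^0_{\ell'}(K)-g^0_\ell(K)$ has conditional variance $\Sigma'_\ell=\int_0^\infty(a_{\ell'}-a_\ell)^2\dd s$.

\begin{lemma}\label{lem:carry}
There is $m>0$ such that, for every sufficiently large $T$,
\[
\limsup_{\ell\to0}\ \E\big[\Sigma'_\ell\,\one_{\Sigma'_\ell\ge cT}\big]\ge e^{-CT}.
\]
\end{lemma}

\begin{proof}
Let $\cB_{t,\ell}$ be the event that $\fint_t^{t+T}(a_{\ell'}-a_\ell)\dd s\ge c_1/2$. By the Cauchy--Schwarz inequality,
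\[
\int_0^\infty\one_{\cB_{t,\ell}}\dd t\lesssim\Sigma'_\ell\,\one_{\Sigma'_\ell\ge cT}.
\]
It therefore suffices to prove that, for all $t$ large in terms of $T$,
\begin{equation}\label{eq:goal}
\int_{e^{-2\lambda_1t}}^{e^{-\lambda_1t/2}}\Pb(\cB_{t,\ell})\,\frac{\mathrm d\ell}\ell\ge e^{-CT}.
\end{equation}
Indeed, integrating \eqref{eq:goal} over $t\in[t_*,2t_*]$ produces a suitable $\ell$ with $\lambda_1t_*/2\le\log(1/\ell)\le4\lambda_1t_*$.

Shift time by $t$. The observation is then made at time $t$, and for $0\le s\le T$ the quantity $a_\ell(t+s)$ becomes
\[
\tilde a_\ell(s)=\int K(y)\,b\big(\phi_{t,-s}(x_t+\ell y)\big)\dd y .
\]
Let $\Pb'$ be the probability conditioned on $\cH_T\cap\{|x-\bar x|\le c_2/T\}$. This event belongs to $\mathscr F_0$, has probability at least $e^{-CT}$, and implies $V(u_0)\le C$.

Let $t_1=m_1\log T$, with $m_1\ge1$ chosen below. By Lemma \ref{lem:mom} and Proposition \ref{prop:known}(i), there are constants $R$ and $C_2$, independent of $T$ and $m_1$, such that
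\[
\max(Z_0,J_0,Z_{t_1},J_{t_1})\le R,\qquad U_{t_1}\le C_2t_1,\qquad|U_t-U_{t_1}-\lambda_1t|\le\lambda_1t/4
\]
with $\Pb'$-probability at least $3/4$ for all large $t$. The last condition comes from the ergodic theorem. On this event, call $\ell$ \emph{admissible} if $r_R/e\le\ell e^{U_t-U_{t_1}}\le r_R$. The admissible $\ell$ form a set of $\mathrm d\ell/\ell$-measure one, contained in the range of \eqref{eq:goal}.

Set $m=C_2m_1+2$. For admissible $\ell$ we have $\ell'e^{U_t}\le r_RT^{-2}$. By Lemma \ref{lem:chart}, the set $\phi_{t,0}(x_t+\ell'B_1)$ lies within $c_2/T$ of $x$. Lemma \ref{lem:trap} then gives
\begin{equation}\label{eq:narrow}
\tilde a_{\ell'}(s)\ge c_1\qquad\text{for }0\le s\le T .
\end{equation}

For admissible $\ell$, the map $\phi_{t,t_1}(x_t+\ell\,\cdot)$ is $600R^2$-regular. Apply Lemma \ref{lem:filament} at time $t_1$ to $f_s=b\circ\phi_{t_1,-s}/\|b\|_{L^\infty}$, and integrate \eqref{eq:fil} with respect to $\mathrm d\ell/\ell$. The density of $\Pb'$ with respect to $\Pb(\,\cdot\mid\cH_T)$ is $O(T^2)$, so
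\[
\E'\int_{\ell\text{ admissible}}|\tilde a_\ell(s)|\,\frac{\mathrm d\ell}\ell\lesssim T^2\,\E\big[V(u_{t_1})^{1/2}\|f_s\|_{H^{-1}}^{c}\,\big|\,\cH_T\big]\lesssim T^2e^{-ct_1}.
\]
The last step uses \eqref{eq:mix}, applied to the bounded $\mathscr G_0$-measurable function $b\circ\phi_{0,-s}$. Fix $m_1$ so that the right side is $O(1/T)$.

For large $T$, the set where $\ell$ is admissible and $\fint_0^T|\tilde a_\ell(s)|\dd s\le c_1/2$ then has $\Pb'\times\mathrm d\ell/\ell$-measure at least $1/2$. By \eqref{eq:narrow}, the shifted event $\cB_{t,\ell}$ occurs on this set. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:C}(a)}]
Let $p$ be large and take $T=p$ in Lemma \ref{lem:carry}. Along a sequence $\ell\to0$,
\[
\E|X_\ell|^p\ge(cp)^{p/2}\,\E(\Sigma'_\ell)^{p/2}\ge(cp)^{p-1}e^{-Cp},\qquad\text{so}\qquad\|X_\ell\|_p\ge cp .
\]
On the other hand, the Littlewood--Paley piece at frequency $N$ of the test function defining $X_\ell$ has $L^1$ norm $O(\min(N\ell,1,1/(N\ell')))$. Since $x$ is uniform,
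\[
\|X_\ell\|_p\lesssim\sum_N\min\Big(N\ell,\,1,\,\frac1{N\ell'}\Big)\|\pi_Ng^0(x)\|_p .
\]
The coefficients sum to $O(\log p)$. By Theorem \ref{thm:B} and \eqref{eq:exp}, the upper limit of the right side as $\ell\to0$ is at most $C\log p\,\|G(K_\pi)\|_p$. Using \eqref{eq:exp} once more, we obtain
\[
\frac{cp}{\log p}\le\|G(K_\pi)\|_p\le Cp .
\]
This extends to all $p\ge2$ because $\|G(K_\pi)\|_2>0$, and it gives the bounds on $F_p^*$.

The upper bound on the tail follows from \eqref{eq:exp}. For the lower bound, the Paley--Zygmund inequality applied to $|G(K_\pi)|^p$ gives
\[
\Pb\big(|G(K_\pi)|\ge cp/\log p\big)\ge(c/\log p)^{2p}.
\]
Finally, $G(K_\pi)$ is a mixture of centered Gaussians, and by the above its variance is not constant. The strict form of Jensen's inequality shows that $F_p^*$ exceeds the Gaussian value for every $p>1$.
\end{proof}

\end{document}
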